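\documentclass{amsart}
\usepackage{esint,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title{Optimal Sobolev Embeddings for Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth, compactly supported connection $A$ on $\R^d$, $d\geq3$, with compact structure group has a gauge $g$ in which
\[
\|A^g\|_{L^{d/(d-1),1}(\R^d)}\leq C\|F_A\|_{L^1(\R^d)},
\]
and, for each $1<p<2$, a gauge in which $\|DA^g\|_{L^p(\R^d)}\leq C\|F_A\|_{L^p(\R^d)}$. The gauges are smooth outside a closed set of codimension four, and the curvature is not assumed to be small in any norm. The first estimate is the non-abelian form of the optimal Lorentz embedding for $L^1$. The second extends Uhlenbeck's estimate to large curvature and to supercritical dimensions. It fails at $p=2$ when $d\geq4$.
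\end{abstract}

\maketitle

\section{Introduction}
Our principal result is the following pair of inequalities.

\begin{theorem}\label{main}
Let $d\geq3$, let $G$ be a compact connected Lie group with Lie algebra $\mathfrak g$, and let $A$ be a smooth, compactly supported $\mathfrak g$-valued one-form on $\R^d$.
\begin{enumerate}
\item[(i)] There is a gauge $g$ such that
\begin{align}\label{endpoint}
\|A^g\|_{L^{d/(d-1),1}(\R^d)}\leq C\|F_A\|_{L^1(\R^d)}.
\end{align}
\item[(ii)] For each $1<p<2$ there is a gauge $g$ such that
\begin{align}\label{gradient}
\|DA^g\|_{L^p(\R^d)}+\|A^g\|_{L^{dp/(d-p)}(\R^d)}\leq C\|F_A\|_{L^p(\R^d)}.
\end{align}
If $G$ is semisimple, one has in addition $\|A^g\|^2_{L^{2p}(\R^d)}\leq C\|F_A\|_{L^p(\R^d)}$.
\end{enumerate}
The constants depend only on $d$, $G$ and $p$.
\end{theorem}

Here $F_A=dA+A\wedge A$ is the curvature, $A^g=g^{-1}dg+g^{-1}Ag$, and $D$ is the ordinary distributional gradient. A \emph{gauge} is a $G$-valued map of class $W^{1,2}_{loc}$ that is smooth outside a closed set of Hausdorff dimension at most $d-4$. In three dimensions it is therefore smooth.

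Our starting point is the inequality of Spector \cite{Sp},
\begin{align}\label{spector}
\|I_\alpha F\|_{L^{d/(d-\alpha),1}(\R^d)}\leq C\|F\|_{L^1(\R^d)},
\end{align}
for the Riesz potential of a closed one-form $F$. Hernandez and Spector \cite{HS} and Stolyarov \cite{Sto} extended it to other constraints, among them closed two-forms in dimension $d\geq3$; see also \cite{HRS}. This sharpened the Lebesgue space estimates of Bourgain and Brezis \cite{BB}, Lanzani and Stein \cite{LS}, and Van Schaftingen \cite{VS}. For two-forms and $\alpha=1$, the estimate says that an integrable magnetic field has a vector potential in $L^{d/(d-1),1}$. This is \eqref{endpoint} for $G=U(1)$.

All of these results concern linear constraints, and their proofs rest on superposition or on convolution. Neither tool is available for a non-abelian group. The constraint on $F_A$ is then the Bianchi identity, whose coefficients involve the unknown $A$, and an average of gauges is not a gauge. Theorem \ref{main}(i) shows that the optimal embedding persists nonetheless.

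The method also applies for $p>1$. The basic result there is due to Uhlenbeck \cite{U}: if $d/2\leq p<d$ and $F_A$ is small in $L^{d/2}$ on a ball, then there is a Coulomb gauge in which $\|A^g\|_{W^{1,p}}\leq C\|F_A\|_{L^p}$. Meyer and Rivi\`ere \cite{MR} and Tao and Tian \cite{TT} replaced this hypothesis by smallness in a scale invariant Morrey space. For large curvature in dimension four and $G=SU(2)$, Petrache and Rivi\`ere \cite{PR1} found a singular gauge in which $\|A^g\|_{L^{4,\infty}}$ is bounded by a function of $\|F_A\|_{L^2}$, and Wang \cite{W} obtained such a bound in a Coulomb gauge.

When $p<d/2$, a bound on $\|F_A\|_{L^p}$ need not make the curvature small in the scale invariant sense on any ball, so there are no Uhlenbeck gauges to patch together. We are not aware of an earlier estimate for $DA^g$ in this range in terms of $\|F_A\|_{L^p}$ alone. The assumption of compact support is easily removed.

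\begin{corollary}\label{local}
Let $d\geq3$ and $1<p<2$.
\begin{enumerate}
\item[(i)] Let $G$ be compact and connected. A smooth connection on the ball $B_4\subset\R^d$ has a gauge on $B_1$ with $\|A^g\|_{W^{1,p}(B_1)}\leq C\|F_A\|_{L^p(B_4)}$, and one with $\|A^g\|_{L^{d/(d-1),1}(B_1)}\leq C\|F_A\|_{L^1(B_4)}$.
\item[(ii)] Let $G$ be compact, connected and simply connected, and let $M$ be a closed Riemannian $d$-manifold. A smooth connection on any principal $G$-bundle over $M$ has a global gauge with
\[
\|A^g\|_{W^{1,p}(M)}+\|A^g\|^2_{L^{2p}(M)}\leq C(M,G,p)\big(1+\|F_A\|_{L^p(M)}\big).
\]
\end{enumerate}
\end{corollary}

In (ii) a gauge is a section of the bundle with the regularity described above. A consequence is a compactness theorem in which the exponent is unrelated to the dimension. Compare \cite{U} for $p>d/2$, and the closure theorem of \cite{PR2} for $p=2$, $d=5$.

\begin{corollary}\label{compact}
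Let $G$ and $M$ be as in Corollary \ref{local}(ii), and let $A_i$ be smooth connections on principal $G$-bundles over $M$ whose curvatures are bounded in $L^p$ for some $1<p<\infty$. Let $1<r<2$ and $r\leq p$. After passing to a subsequence and choosing gauges, $A_i$ converges weakly in $W^{1,r}$ and strongly in $L^2$ to a one-form $A$, and $F_{A_i}\rightharpoonup F_A$ in $L^p$.
\end{corollary}

The familiar concentration of instantons shows that the range $p<2$ cannot be closed.

\begin{proposition}\label{sharp}
Let $d\geq4$ and $G=SU(2)$. There are smooth connections $A_\epsilon$ on $B_4$, with curvatures bounded in $L^2$, such that both $\inf_g\|A_\epsilon^g\|_{W^{1,2}(B_1)}$ and $\inf_g\|A^g_\epsilon\|_{L^4(B_1)}$ tend to infinity as $\epsilon\to0$.
\end{proposition}

Let us describe the proof. We first need a gauge invariant substitute for the Riesz potential. The function $I_1|F_A|$ is too large, because it ignores cancellation. We use instead the mean deviation $H_j(x)$ from the identity of the holonomy around rectangles of size $2^j$ near $x$, defined in \eqref{defH} below. The counterpart of \eqref{spector} is

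\begin{theorem}\label{holonomy}
Let $d\geq3$ and $\alpha\in(0,d)$. For every smooth, compactly supported $\mathfrak{so}(n)$-valued one-form $A$ on $\R^d$,
\[
\sum_{j\in\Z}2^{j(\alpha-2)}\|H_j\|_{L^{d/(d-\alpha),1}(\R^d)}\leq C(\alpha,d)\|F_A\|_{L^1(\R^d)}.
\]
\end{theorem}

Its proof uses only triangle inequalities for holonomy. As in \cite{ASW,Sto}, cancellation is paid for by the decrease of an $L^1$ norm from one scale to the next.

Next we relax the notion of gauge. A \emph{frame} is a smooth map $U:\R^d\to\R^{n\times N}$ with $UU^T=I$, where $N$ is arbitrary. Thus a frame embeds the bundle isometrically in a trivial one, as in the work of Narasimhan and Ramanan \cite{NR}. Unlike gauges, frames can be glued by partitions of unity. Writing $\nabla=D+A$, we prove

\begin{lemma}\label{frame}
For $A$ as in Theorem \ref{holonomy} there is a frame $U$ such that
\[
|\nabla U|\leq C(d,n)\,m,\qquad\text{where } m:=\sum_{j\in\Z}2^{-j}H_j.
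\]
\end{lemma}

The frame is built from averages of parallel transports, a device familiar from Ba{\l}aban's work on lattice gauge fields \cite{Ba}. Since holonomies are bounded, $m^2$ is dominated by the maximal function of $|F_A|$. This allows us to regularize $U$ by a linear equation and to estimate two derivatives. Finally, we pass from frames to gauges by a random projection, in the spirit of Hardt and Lin \cite{HL}. Codimension four enters at this step, because a simply connected Lie group is $2$-connected.

Two questions are left open. Our gauges need not satisfy the Coulomb condition. Also, at $p=2$ we obtain a weak-type estimate only on average over a random gauge (see \eqref{weak}), so that we do not recover the four-dimensional $L^{4,\infty}$ bounds of \cite{PR1,W}.

Section \ref{prelim} fixes notation and collects elementary facts about holonomy, together with the results we quote. Section \ref{lemmas} contains the estimate across scales, the construction of frames, and the passage to gauges. The results stated above are deduced in Section \ref{proofs}.

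\section{Preliminaries}\label{prelim}
Until the proof of Theorem \ref{main}, $d\geq3$ and $A$ is a smooth, compactly supported one-form with values in $\mathfrak{so}(n)$. We write $F=F_A$ and assume $F\not\equiv0$, since a flat connection has a parallel gauge. The Hilbert--Schmidt and operator norms of a matrix are $|\cdot|$ and $\|\cdot\|$. Constants $C$ never depend on $A$ or on the number $N$ of columns of a frame. Constants $C_A$ may depend on $A$. We write $\M$ for the Hardy--Littlewood maximal operator.

For matrix-valued $U$ we put $\nabla_kU=\partial_kU+A_kU$ and $\Delta_A=\sum_k\nabla_k\nabla_k$. Then
\begin{align}\label{calculus}
\partial_k(U^TV)=(\nabla_kU)^TV+U^T\nabla_kV,\qquad \nabla_k\nabla_l-\nabla_l\nabla_k=F_{kl}.
\end{align}
Suppose that $A$ takes values in the Lie algebra of $G\subset SO(n)$, and that $\pi$ is a smooth map between spaces of matrices with $\pi(hv)=h\pi(v)$ for $h\in G$. Differentiating in $h$ gives the chain rules
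\begin{align}\label{chain}
\nabla\pi(u)=D\pi(u)\nabla u,\qquad \nabla^2\pi(u)=D\pi(u)\nabla^2u+D^2\pi(u)(\nabla u,\nabla u).
\end{align}
If the singular values of $V$ lie between two fixed positive constants, then $\tilde V=(VV^T)^{-1/2}V$ satisfies $\tilde V\tilde V^T=I$ and
\begin{align}\label{normalize}
|\nabla\tilde V|\leq C|\nabla V|,\qquad|\nabla^2\tilde V|\leq C(|\nabla^2V|+|\nabla V|^2).
\end{align}

All rectangles and boxes have sides parallel to the axes. For a two-dimensional rectangle $R$, let $\eta(R)=\|\operatorname{Hol}(\partial R)-I\|$, where $\operatorname{Hol}$ denotes holonomy. This number does not depend on the base point or the orientation. If a disc is tiled by rectangles, the holonomy of its boundary is a product of conjugates of their holonomies. Consequently:
\begin{enumerate}
\item[(H1)] if $R$ is tiled by rectangles $R_i$, then $\eta(R)\leq\sum_i\eta(R_i)$;
\item[(H2)] the value of $\eta$ on one face of a three-dimensional box is at most the sum of its values on the other five;
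\item[(H3)] $\eta(R)\leq\min\{2,\int_R|F|\,d\mathcal H^2\}$.
\end{enumerate}
The last property follows from (H1) by using very fine tilings.

Let $R_{kl}(x;a,b)=x+[0,a]e_k+[0,b]e_l$. Let $\Phi(x)=(1+|x|^2)^{-d}$ and $\Phi_j=2^{-jd}\Phi(2^{-j}\cdot)$. We define
\begin{align}\label{defH}
\omega_j(x)=\sum_{k<l}\int_0^4\!\!\int_0^4\eta\big(R_{kl}(x;2^ja,2^jb)\big)\,da\,db,\qquad H_j=\omega_j*\Phi_j.
\end{align}
The functions $H_j$ are smooth and positive. Since $|D\Phi|\leq C\Phi$, property (H3) gives
\begin{align}\label{Hbounds}
|DH_j|\leq C2^{-j}H_j,\qquad H_j\leq C\min\{1,\,4^j|F|*\Phi_j\}.
\end{align}
Summing over $j$ as in Hedberg \cite{He}, we see that $m$ is continuous and
\begin{align}\label{mbounds}
0<m\leq C\min\big\{I_1|F|,\,(\M|F|)^{1/2}\big\}.
\end{align}
For $j\in\Z\cup\{\infty\}$ put $\Theta_j=\sum_{i\leq j}H_i$. As $H_i\leq C_A\min\{4^i,2^{i(2-d)}\}$, these series converge uniformly, and $\Theta_\infty(x)\to0$ as $|x|\to\infty$. Moreover $|D\Theta_j|\leq Cm$.

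Let $P(x,y)$ be parallel transport from $y$ to $x$ along the polygon that adjusts the coordinates in the order $1,\dots,d$. It is smooth in $(x,y)$, and $\nabla_xP$ vanishes on the diagonal. Hence $|\nabla_xP(x,y)|\leq C_A|x-y|$ for $|x-y|\leq1$. Set
\[
\tau(x,y,z)=\|P(x,y)P(y,z)-P(x,z)\|.
\]

\begin{proposition}\label{triangle}
We have $\tau(x,y,z)\leq C_A\operatorname{diam}\{x,y,z\}^2$. If $Q$ is the cube of side $2^{j+2}$ centered at $x_0$, then $\fint_{Q^3}\tau\leq CH_j(x_0)$.
\end{proposition}

\begin{proof}
The path from $z$ to $x$ through $y$ consists of steps $\beta_1\cdots\beta_d\alpha_1\cdots\alpha_d$ along the axes. The path $\beta_1\alpha_1\cdots\beta_d\alpha_d$ has transport $P(x,z)$. To pass from the first to the second, move $\alpha_1,\alpha_2,\dots$ to the left in turn. For $k<l$, exchanging $\alpha_k$ with $\beta_l$ changes the transport by $\eta$ of the rectangle
\[
\prod_{i<k}\{x_i\}\times[x_k,y_k]\times\prod_{k<i<l}\{y_i\}\times[y_l,z_l]\times\prod_{i>l}\{z_i\}.
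\]
The first claim follows from (H3). This rectangle is determined by $d+2$ distinct coordinates of $(x,y,z)$. Averaging in them gives $\fint_{Q^3}\tau\leq C\fint_Q\omega_j\leq CH_j(x_0)$.
\end{proof}

We use the following standard facts; see \cite{Gr,St}. The Lorentz quasi-norm $\int_0^\infty|\{|f|>t\}|^{1/q}dt$ is equivalent to the norm of $L^{q,1}$ for $1<q<\infty$. For $q_0<q<q_1$ and $1/q=(1-\vartheta)/q_0+\vartheta/q_1$,
\begin{align}\label{interp}
\|f\|_{L^{q,1}}\leq C\|f\|_{L^{q_0}}^{1-\vartheta}\|f\|_{L^{q_1}}^\vartheta.
\end{align}
If $1<p<\infty$ and a one-form $Y$ with values in a Euclidean space belongs to some $L^q(\R^d)$, $1\leq q<\infty$, then
\begin{align}\label{CZ}
\|DY\|_{L^p}\leq C(d,p)\big(\|\operatorname{div}Y\|_{L^p}+\|\operatorname{curl}Y\|_{L^p}\big).
\end{align}
The constant does not depend on the target, by the Marcinkiewicz--Zygmund theorem. We also need two less elementary results.

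\begin{theorem}[Coifman--Rochberg \cite{CR}]\label{A1}
If $s>1$ and $f=(\M h)^{1/s}$ is finite almost everywhere, then $\M f\leq C(d,s)f$.
\end{theorem}

\begin{theorem}[\cite{HS,Sto}; see {\cite[Corollary 1.2]{HRS}}]\label{abelian}
If $d\geq3$ and $B$ is a smooth, compactly supported real one-form, then $\|I_1dB\|_{L^{d/(d-1),1}}\leq C(d)\|dB\|_{L^1}$.
\end{theorem}

\section{Several Lemmas}\label{lemmas}
We begin with the estimate across scales. For $r>0$ define the measure
\[
d\mu_r=r^{-2}\sum_{k<l}\eta\big(R_{kl}(x;r,r)\big)\,dx.
\]
Let $\mathcal A_r=\mu_r(\R^d)$. For fixed $1<q<\infty$, let $\mathcal N_r=\big(\sum_Q\mu_r(Q)^q\big)^{1/q}$, where $Q$ runs over the cubes of the grid $r\Z^d$. By (H3), $\mathcal N_r\leq\mathcal A_r\leq C\|F\|_{L^1}$.

\begin{lemma}\label{scales}
We have $\sum_{j\in\Z}\mathcal N_{2^j}\leq C(d,q)\|F\|_{L^1}$.
\end{lemma}

\begin{proof}
We show that, for a suitable power $L\geq2$ of two,
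\begin{align}\label{recursion}
\mathcal N_r\leq\tfrac12\mathcal N_{Lr}+C(\mathcal A_r-\mathcal A_{Lr}).
\end{align}
By scaling we may take $r=1$. Fix $x$ and $k<l$. Let $\sigma_0=R_{kl}(x;1,1)$, let $S_t=x+[-t,t]e_k+[-t,t]e_l$ for $t=1,\dots,L/2$, and let $S=S_{L/2}$. Below, $\sigma$ denotes a unit square with vertices in $x+\Z^d$. By (H1),
\begin{align}\label{defect}
\mathcal E_{kl}(x):=\sum_{\sigma\subset S}\eta(\sigma)-\eta(S)\geq0.
\end{align}
The function $\mathcal E=\sum_{k<l}\mathcal E_{kl}$ has integral $L^2(\mathcal A_1-\mathcal A_L)$. Tiling $S$ by $S_t$ and unit squares, we get from (H1)
\[
\eta(S_t)\geq\sum_{\sigma\subset S_t}\eta(\sigma)-\mathcal E_{kl}(x)\geq\eta(\sigma_0)-\mathcal E_{kl}(x).
\]
Choose $i\notin\{k,l\}$, which is possible because $d\geq3$. By (H2) and (H1), $\eta(S_t)$ is at most the sum of $\eta(\sigma)$ over the other five faces of the box $S_t+[0,t]e_i$. These faces lie in $\{y:|y-x|_\infty=t\}$, so different values of $t$ involve different squares. Averaging in $t$ yields
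\[
\eta(\sigma_0)\leq\mathcal E_{kl}(x)+\frac2L\sum_{\sigma\subset x+[-L/2,L/2]^d}\eta(\sigma).
\]
Let $T$ be a cube of the grid $L\Z^d$, and let $Q\subset T$ be a cube of the unit grid. Summing in $k,l$ and integrating over $x\in Q$, we find
\begin{align}\label{spread}
\mu_1(Q)\leq\int_Q\mathcal E+\frac CL\mu_1(3T).
\end{align}
On the other hand, integration of \eqref{defect} over $5T$ gives
\begin{align}\label{coarse}
\mu_1(3T)\leq\mu_L(7T)+\int_{5T}\mathcal E.
\end{align}
By \eqref{spread} we can write $\mu_1(Q)=u_Q+v_Q$, with $0\leq u_Q\leq\int_Q\mathcal E$ and $0\leq v_Q\leq C\mu_1(3T)/L$. The $\ell^q$ norm of $u$ is at most $\int\mathcal E$, while
\[
\sum_{Q\subset T}v_Q^q\leq(C/L)^{q-1}\mu_1(3T)^q.
\]
Together with \eqref{coarse}, this shows that $\mathcal N_1\leq CL^{1/q-1}\mathcal N_L+C\int\mathcal E$, with $C$ independent of $L$. Taking $L$ large proves \eqref{recursion}.

Sum \eqref{recursion} over a finite geometric progression $r=2^iL^j$. The differences telescope, and the terms $\frac12\mathcal N_{Lr}$ are absorbed, except for the last one, which is at most $C\|F\|_{L^1}$. It remains to add the resulting bounds over $0\leq i<\log_2L$.
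\end{proof}

We turn to frames. Fix $\varphi\geq0$ with $\sqrt\varphi\in C_c^\infty((-1,1)^d)$ and $\int\varphi=1$, and put $\varphi_j=2^{-jd}\varphi(2^{-j}\cdot)$.

\begin{lemma}\label{transport}
There are $n\times n$ matrices $\Pi_j(x,y)$, $j\in\Z$, and $\Pi_\infty(x)$, of operator norm at most one and locally Lipschitz in $x$, such that
\begin{gather}
|\nabla_x\Pi_j(x,y)|\leq C\big(m(x)+2^{-j}\big),\qquad|\nabla\Pi_\infty|\leq Cm,\label{Pigrad}\\
\int\varphi_j(y-x)\,\Pi_j\Pi_j^T\,dy\geq\big(1-C_0\Theta_j(x)\big)I,\qquad\Pi_\infty\Pi_\infty^T\geq(1-C_0\Theta_\infty)I,\label{Pilow}
\end{gather}
where $C_0=C_0(d)\geq1$.
\end{lemma}

\begin{proof}
Given $x$, let $X_l$, $l\in\Z$, be independent random points with densities $\varphi_l(\cdot-x)$. For $i<j$ consider the orthogonal matrix
\[
O_{ij}=P(x,X_i)P(X_i,X_{i+1})\cdots P(X_{j-1},X_j).
\]
Let $\bar\Pi_{ij}(x)=\E O_{ij}$, and let $\Pi_{ij}(x,y)$ be the same expectation with $X_j$ replaced by $y$. Proposition \ref{triangle} gives $\|O_{i-1,j}-O_{ij}\|\leq C_A4^i$. Also $P(X_j,X_{j+1})=I$ unless the corresponding polygon meets the support of $A$, an event of probability at most $C_A2^{-j(d-1)}$. Hence the limits
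\[
\Pi_j=\lim_{i\to-\infty}\Pi_{ij},\qquad\Pi_\infty=\lim_{i\to-\infty,\ j\to\infty}\bar\Pi_{ij}
\]
exist uniformly.

Write $\Pi_{ij}$ as an integral over the positions of the points. The variable $x$ then occurs only in $P(x,X_i)$ and in the densities. Differentiating the former contributes at most $C_A2^i$. Suppose the derivative falls on $\varphi_l$, where $i<l<j-1$. Since $\int D\varphi_l=0$, we may subtract from $O_{ij}$ the product in which the vertex $X_l$ is omitted. The difference has norm $\tau(X_{l-1},X_l,X_{l+1})$, so by Proposition \ref{triangle} this term is at most $C2^{-l}H_l(x)$. The same argument bounds the term $l=i$ by $C_A2^i$. The term $l=j-1$ is trivially at most $C2^{-j}$, and so is the additional term $l=j$ that occurs for $\bar\Pi_{ij}$. Passing to the limit gives \eqref{Pigrad}.

Let $O'_{ij}$ be formed with the same $X_j$ and with independent copies of $X_i,\dots,X_{j-1}$. Replace these points one at a time, each time omitting the old vertex and inserting the new one. Proposition \ref{triangle} gives
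\[
\E\|O_{ij}-O'_{ij}\|\leq C_0\Theta_j(x)+C_A4^i.
\]
Since $\int\varphi_j(y-x)\Pi_{ij}\Pi_{ij}^T\,dy=\E[O_{ij}(O'_{ij})^T]$, the first inequality in \eqref{Pilow} follows. For the second, replace $X_j$ as well. This alters the product with probability at most $C_A2^{-j(d-1)}$, which tends to zero as $j\to\infty$.
\end{proof}

At each point we shall use the scales at which $\Theta_j$ crosses a small threshold. At these scales the averages are nondegenerate, and yet $2^{-j}$ is controlled by $m$.

\begin{proof}[Proof of Lemma \ref{frame}]
Let $\epsilon=1/(4C_0)$, and choose $\psi\in C_c^\infty((\epsilon,2\epsilon))$ with $\int\psi^2=1$. For $0<s<1$ define
\[
w_{j,s}=H_{j+1}^{1/2}\,\psi(\Theta_j+sH_{j+1})\quad(j\in\Z),\qquad w_{\infty,s}=\psi(\Theta_\infty+s).
\]
The intervals $(\Theta_j,\Theta_{j+1})$ and $(\Theta_\infty,\Theta_\infty+1)$ tile $(0,\Theta_\infty+1)$. A change of variables therefore gives
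\begin{align}\label{partition}
\sum_{j\in\Z\cup\{\infty\}}\int_0^1w_{j,s}^2\,ds=1.
\end{align}
If $w_{j,s}(x)\neq0$, then $\Theta_j(x)\leq2\epsilon$. If in addition $j$ is finite, then
\begin{align}\label{active}
\epsilon\leq\Theta_{j+1}(x)\leq2^{j+1}m(x),\qquad\text{so that}\qquad2^{-j}\leq Cm(x).
\end{align}
For finite $j$, \eqref{Hbounds} and the bound $|D\Theta_j|\leq Cm$ imply
\[
|Dw_{j,s}|\leq C2^{-j}|w_{j,s}|+Cm\,H_{j+1}^{1/2}\,|\psi'(\Theta_j+sH_{j+1})|.
\]
Also $|Dw_{\infty,s}|\leq Cm|\psi'(\Theta_\infty+s)|$. By \eqref{active} and the same change of variables,
\begin{align}\label{weightgrad}
\sum_{j\in\Z\cup\{\infty\}}\int_0^1|Dw_{j,s}|^2\,ds\leq Cm^2.
\end{align}

Consider the Hilbert space
\[
\mathcal K=L^2\big(\Z\times(0,1)\times\R^d;\R^n\big)\oplus L^2\big((0,1);\R^n\big),
\]
and let $U(x):\mathcal K\to\R^n$ be the integral operator with the kernels
\[
(j,s,y)\mapsto w_{j,s}(x)\,\varphi_j(y-x)^{1/2}\,\Pi_j(x,y),\qquad s\mapsto w_{\infty,s}(x)\,\Pi_\infty(x).
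\]
By \eqref{Pilow} and \eqref{partition}, $\frac12I\leq UU^T\leq I$. Differentiating $\varphi_j^{1/2}$ costs $C2^{-j}$ in $L^2(dy)$. Hence \eqref{Pigrad}, \eqref{partition}, \eqref{active} and \eqref{weightgrad} show that $U$ is locally Lipschitz, with $|\nabla U|\leq Cm$.

For large $|x|$ we have $\Theta_\infty(x)<\epsilon$, so only the second kernel is present. It follows that the rows of $U(x)$, $x\in\R^d$, form a precompact subset of $\mathcal K$. We may thus restrict $U$ to a finite dimensional subspace of $\mathcal K$ while keeping $UU^T\geq\frac14I$. This does not increase $|\nabla U|$. Since $m$ is continuous and positive, a partition of unity and mollification give a smooth map with the same bounds, up to a constant factor. We conclude by \eqref{normalize}.
\end{proof}

The next lemma gains a second derivative.

\begin{lemma}\label{second}
For every $1<p<\infty$ there is a frame $V$ with
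\[
\|\nabla^2V\|_{L^p}+\|\nabla V\|_{L^{2p}}^2\leq C(d,n,p)\|F\|_{L^p}.
\]
\end{lemma}

\begin{proof}
Let $U$ be the frame of Lemma \ref{frame}. Fix $s\in(1,p)$ and put $f=(\M|F|^s)^{1/s}$. This function is bounded, continuous and positive, and
\[
|F|\leq f,\qquad m^2\leq Cf,\qquad\|f\|_{L^p}\leq C\|F\|_{L^p}.
\]

\emph{Step 1: a potential estimate.} Fix $x$, and set $f_t=\fint_{B(x,t)}f$ and $\theta(r)=\int_0^rtf_t\,dt$. By Theorem \ref{A1},
\begin{align}\label{Aone}
f_t\leq Cf(y)\quad\text{for }|y-x|\leq t,\qquad f_{t'}\leq Cf_t\quad\text{for }t'\geq t.
\end{align}
In particular $\theta(2r)\leq C\theta(r)$ and $r^2f_r\leq C\theta(r)$. We claim that
\begin{align}\label{potential}
\int_{B(x,r)}\left(\frac{m(y)}{|x-y|^{d-1}}+\frac{f(y)}{|x-y|^{d-2}}\right)dy\leq C\big(\theta(r)+\theta(r)^{1/2}\big).
\end{align}
The second term contributes at most $C\theta(2r)$. To treat the first, note that \eqref{Aone} gives $\fint_{B(x,t)}f*\Phi_j\leq Cf_{\max\{t,2^j\}}$. Hence, by \eqref{Hbounds},
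\[
\fint_{B(x,t)}m\leq Ctf_t+C\sum_{2^j>t}\min\{2^{-j},2^jf_{2^j}\}.
\]
The first term of \eqref{potential} contributes at most $C\int_0^{2r}\fint_{B(x,t)}m\,dt$, which is therefore bounded by
\[
C\theta(2r)+C\sum_{2^j\leq r}4^jf_{2^j}+Cr\sum_{2^j>r}\min\{2^{-j},2^jf_r\}\leq C\theta(r)+Crf_r^{1/2}.
\]
This proves \eqref{potential}.

\emph{Step 2: a frame with controlled Laplacian.} For $K\geq1$ and $R>0$, solve the coercive linear problem
\[
-\Delta_AV+KfV=KfU\quad\text{in }B_R,\qquad V=U\quad\text{on }\partial B_R.
\]
The solution belongs to $W^{2,q}(B_R)$ for all finite $q$. As $|U|^2=n$, we have $\Delta|V|^2\geq Kf(|V|^2-n)$, and the maximum principle gives $|V|^2\leq n$. Let $W=V-U$, $z=|W|^2$ and $J_k=\langle\nabla_kU,W\rangle$, all extended by zero. Then
\begin{align}\label{subsol}
-\tfrac12\Delta z+Kfz=\operatorname{div}J-\langle\nabla U,\nabla W\rangle-|\nabla W|^2\leq\operatorname{div}J+\tfrac14|\nabla U|^2.
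\end{align}
This holds on all of $\R^d$, because $z$, $Dz$ and $J$ vanish on $\partial B_R$. Note that $z\leq4n$, $|J|\leq Cm$ and $|\nabla U|^2\leq Cf$.

Fix $x$, and let $\bar z(t)$ be the mean of $z$ over $\partial B(x,t)$. Multiply \eqref{subsol} by the Green function $\Gamma_r$ of $B(x,r)$ with pole $x$, and integrate. By \eqref{potential},
\begin{align}\label{green}
z(x)+2K\int_{B(x,r)}\Gamma_rfz\leq\bar z(r)+\mathcal R(r),\qquad\mathcal R(r):=C\big(\theta(r)+\theta(r)^{1/2}\big).
\end{align}
In particular $\bar z(t)\geq z(x)-\mathcal R(r)$ for all $t\leq r$. On the other hand, \eqref{Aone} gives
\[
\int_{B(x,r)}\Gamma_rfz\geq c\int_0^{r/2}tf_t\,\bar z(t)\,dt\geq c'\theta(r)\big(z(x)-\mathcal R(r)\big).
\]
If $\theta(r)=K^{-1/2}$ for some $r$, these inequalities imply
\[
z(x)\leq\mathcal R(r)+CK^{-1/2}\leq CK^{-1/4}.
\]
Otherwise $\theta<K^{-1/2}$ everywhere. Since $\bar z(r)=0$ for large $r$, the same bound then follows directly from \eqref{green}.

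Fix $K=K(d,n,p)$ so that $z\leq1/4$. Letting $R\to\infty$ and using interior estimates, we obtain $V$ on $\R^d$, locally in every $W^{2,q}$, with
\begin{align}\label{laplace}
|V-U|\leq\tfrac12,\qquad|\Delta_AV|\leq Cf.
\end{align}

\emph{Step 3: the Calder\'on--Zygmund estimate.} We first check that the relevant norms are finite. Since $A$ has compact support, \eqref{laplace} shows that $\Delta V\in L^p$. As $V$ is bounded, the Calder\'on--Zygmund and Liouville theorems give $D^2V\in L^p$, and the Gagliardo--Nirenberg inequality gives $DV\in L^{2p}$.

Now put $Y_k=U^T\nabla_kV$. Then $|Y|=|\nabla V|$, and by \eqref{calculus}
\begin{align}\label{DY}
\partial_lY_k=U^T\nabla_l\nabla_kV+(\nabla_lU)^T\nabla_kV.
\end{align}
Thus $|\operatorname{div}Y|+|\operatorname{curl}Y|\leq C(f+m|Y|)$, and \eqref{CZ} yields
\begin{align}\label{first}
\|DY\|_{L^p}\leq C\big(\|f\|_{L^p}+\|f\|_{L^p}^{1/2}\|Y\|_{L^{2p}}\big).
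\end{align}
Moreover $Y=D(U^TV)-(\nabla U)^TV$, where $|U^TV|\leq C$. Comparing $Y$ with its mollification at scale $r$, we find
\[
|Y|\leq C\big(r\M|DY|+r^{-1}+\M m\big).
\]
Optimization in $r$, as in \cite{MS}, gives
\[
\|Y\|_{L^{2p}}^2\leq C\big(\|DY\|_{L^p}+\|f\|_{L^p}\big).
\]
Together with \eqref{first}, this shows that $\|DY\|_{L^p}+\|Y\|^2_{L^{2p}}\leq C\|f\|_{L^p}$. By \eqref{DY}, the asserted estimate holds for $V$.

Finally, the singular values of $V$ lie in $[\frac12,\frac32]$. We approximate $V$ by a smooth map, uniformly and in the two norms of the statement, and apply \eqref{normalize}.
\end{proof}

It remains to turn a frame into a gauge. In the next two lemmas, $G\subset SO(n)$ is compact, connected and simply connected. The first is an equivariant version of the singular retraction of Hardt and Lin \cite{HL}. Let $\mathcal S=\{v\in\R^{n\times\nu}:vv^T=I\}$, where $\nu>n$.

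\begin{lemma}\label{retraction}
There are a closed $G$-invariant set $Z\subset\mathcal S$ and a smooth map $\pi:\mathcal S\setminus Z\to G$ such that $\pi(hv)=h\pi(v)$ for $h\in G$ and, with $\delta=\operatorname{dist}(\cdot,Z)$,
\[
|D\pi|\leq C\delta^{-1},\qquad|D^2\pi|\leq C\delta^{-2},\qquad\operatorname{vol}\{\delta<t\}\leq Ct^4.
\]
\end{lemma}

\begin{proof}
The group $G$ acts freely and isometrically on $\mathcal S$, so $\mathcal S\to B=\mathcal S/G$ is a principal bundle over a closed manifold. Triangulate $B$ smoothly. Since $\pi_2$ of a Lie group vanishes, $G$ is $2$-connected. Hence the bundle has a Lipschitz section $\varsigma$ over the $3$-skeleton $B^{(3)}$.

Let $B'$ be the subcomplex of the barycentric subdivision spanned by the barycenters of simplices of dimension at least four. It has codimension four. Each simplex of the subdivision is the join of a face in $B^{(3)}$ and a face in $B'$. Following the segments of these joins defines a retraction $\rho:B\setminus B'\to B^{(3)}$, whose local Lipschitz constant is at most $C/\operatorname{dist}(\cdot,B')$.

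Fix a smooth connection on $\mathcal S\to B$, and extend $\varsigma$ by parallel transport from $\rho(b)$ to $b$ along these segments. Within a simplex, transport along a segment depends smoothly on its endpoints. So the extension obeys the same Lipschitz bound as $\rho$. Let $Z$ be the preimage of $B'$, and define $\pi_0(h\varsigma(b))=h$. This map is equivariant and satisfies $|D\pi_0|\leq C/\delta$. The volume bound holds because $B'$ has codimension four.

To smooth $\pi_0$, take a regularized distance $\tilde\delta$ to $Z$ \cite[Chapter VI]{St}, and make it invariant by averaging over $G$. Average $\pi_0(v')$ over $v'\in\mathcal S$ against the normalized weight $\chi\big(|v-v'|/(\kappa\tilde\delta(v))\big)$, where $\chi$ is a smooth cutoff and $\kappa$ is small and fixed. The result is an equivariant matrix-valued function of $v$. It has the required derivative bounds and lies within $C\kappa$ of $G$. Compose it with the nearest point projection onto $G$, which commutes with left multiplication by $G$.
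\end{proof}

\begin{lemma}\label{projection}
Suppose that $A$ takes values in $\mathfrak g$, and let $U$ be a frame. There is a random gauge $g$ such that, for all $x$ and $t>0$,
\begin{align*}
\Prob\big(|A^g(x)|>t\big)&\leq Ct^{-4}|\nabla U(x)|^4,\\
\Prob\big(|DA^g(x)|>t\big)&\leq Ct^{-2}\big(|\nabla U(x)|^4+|\nabla^2U(x)|^2\big).
\end{align*}
Here $C=C(d,G)$. Almost surely $A^g\in W^{1,1}_{loc}$, and $F_{A^g}=g^{-1}Fg$.
\end{lemma}

\begin{proof}
Let $\Xi$ be an $N\times\nu$ matrix with independent standard Gaussian entries, where $\nu=\nu(d,n)$ is large, and put $u=U\Xi$. For each $x$, the matrix $u(x)$ is standard Gaussian. Let $\lambda(v)$ denote the least singular value of $v\in\R^{n\times\nu}$. Then $\lambda(u)^{-2}\leq\operatorname{tr}(uu^T)^{-1}$, which is a sum of $n$ reciprocals of chi-square variables with $\nu-n+1$ degrees of freedom. So $\lambda(u)^{-1}$ has finite moments of all orders below $\nu-n+1$. In particular, almost surely $\lambda(u)^{-d}\in L^1_{loc}(\R^d)$. Since $\lambda(u)$ is locally Lipschitz, it then vanishes nowhere.

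Thus $y=(uu^T)^{-1/2}u$ is almost surely a smooth map into $\mathcal S$. The first two derivatives of $v\mapsto(vv^T)^{-1/2}v$ are bounded by $C(1+|v|)^3(1+\lambda(v)^{-1})^5$. The arrays $\nabla u=(\nabla U)\Xi$ and $\nabla^2u=(\nabla^2U)\Xi$ are Gaussian, with second moments $\nu|\nabla U|^2$ and $\nu|\nabla^2U|^2$. For $\nu$ large, \eqref{chain} and H\"older's inequality therefore give
\begin{align}\label{moments}
\E|\nabla y|^4\leq C|\nabla U|^4,\qquad\E|\nabla^2y|^2\leq C\big(|\nabla U|^4+|\nabla^2U|^2\big).
\end{align}

Multiplying $\Xi$ on the right by an element of $O(\nu)$ does not change its law. It rotates $y$, and it preserves $|\nabla y|$ and $|\nabla^2y|$. Since $O(\nu)$ acts transitively on $\mathcal S$, the point $y(x)$ is uniformly distributed and independent of these two norms at $x$.

Set $g=\pi(y)$ off the closed set $\Sigma=y^{-1}(Z)$. We have $A^g=g^T\nabla g$. By \eqref{calculus}, \eqref{chain} and Lemma \ref{retraction},
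\[
|A^g|\leq C\frac{|\nabla y|}{\delta(y)},\qquad|DA^g|\leq C\frac{|\nabla y|^2+|\nabla^2y|}{\delta(y)^2}.
\]
As $\Prob(\delta(y(x))<t)\leq Ct^4$, the two tail bounds follow from independence and \eqref{moments}.

Almost surely, $\delta(y)^{-q}$ is locally integrable for every $q<4$. Since $y$ is locally Lipschitz, the $r$-neighborhood of any bounded part of $\Sigma$ has measure $O(r^q)$. Hence $\Sigma$ has dimension at most $d-4$, and it is empty if $d=3$. In particular, almost every line parallel to an axis misses $\Sigma$. The tail bounds show that, almost surely, the pointwise derivatives satisfy $Dg\in L^2_{loc}$ and $DA^g\in L^1_{loc}$. They are therefore the distributional derivatives. The identity for the curvature holds off $\Sigma$, hence almost everywhere.
\end{proof}

\section{Proofs of the Main Results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{holonomy}]
Fix $1<q<\infty$, $k<l$ and $a,b\in(0,4)$. Let $T$ be the diagonal matrix with entries $a,b$ in positions $k,l$ and entries $1$ elsewhere. The curvature of $A'=T^*A$ has $L^1$ norm at most $C\|F\|_{L^1}/(ab)$. Let $\mu'_r$ and $\mathcal N'_r$ be the quantities of Lemma \ref{scales} for $A'$.

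Put $r=2^j$ and $h_j(x)=\eta(R_{kl}(x;ra,rb))$. For each cube $Q$ of the grid $r\Z^d$ we have $\int_{TQ}h_j\leq ab\,r^2\mu'_r(Q)$. Each grid cube meets at most $C/(ab)$ of the boxes $TQ$, and each such box meets at most $C$ grid cubes. By the inequalities of Young and H\"older,
\[
\|h_j*\Phi_j\|_{L^q}\leq Cr^{d/q-d}\Big(\sum_Q\Big(\int_Qh_j\Big)^q\Big)^{1/q}\leq Cr^{d/q-d+2}(ab)^{1/q}\mathcal N'_r.
\]
Lemma \ref{scales} now gives
\[
\sum_j2^{j(d-2-d/q)}\|h_j*\Phi_j\|_{L^q}\leq C(ab)^{1/q-1}\|F\|_{L^1}.
\]
The right side is integrable over $(0,4)^2$. Integrating, and summing in $k,l$, we get
\[
\sum_j2^{j(d-2-d/q)}\|H_j\|_{L^q}\leq C\|F\|_{L^1}.
\]
Apply this with two exponents $q_0<d/(d-\alpha)<q_1$. The theorem follows from \eqref{interp} and H\"older's inequality for the sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $G$ is simply connected, and realize it as a subgroup of $SO(n)$.

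For (i), let $q=d/(d-1)<2$. Apply Lemma \ref{projection} to the frame of Lemma \ref{frame}. Then $\E|A^g|^2\leq Cm^2$. On the set $E_k=\{2^k<m\leq2^{k+1}\}$, H\"older's inequality gives
\[
\E\|A^g\chi_{E_k}\|_{L^{q,1}}\leq C|E_k|^{1/q-1/2}\,\E\|A^g\|_{L^2(E_k)}\leq C2^k|E_k|^{1/q}.
\]
Sum in $k$ and use Theorem \ref{holonomy} with $\alpha=1$:
\[
\E\|A^g\|_{L^{q,1}}\leq C\|m\|_{L^{q,1}}\leq C\|F\|_{L^1}.
\]
Some realization of $g$ therefore satisfies \eqref{endpoint}.

For (ii), apply Lemma \ref{projection} to the frame $V$ of Lemma \ref{second}. Because $p<2$, integration of the tail bounds gives
\[
\E\int_{\R^d}\big(|A^g|^{2p}+|DA^g|^p\big)\leq C\int_{\R^d}\big(|\nabla V|^{2p}+|\nabla^2V|^p\big)\leq C\|F\|_{L^p}^p.
\]
Choose a realization satisfying this bound. Since $A^g\in L^{2p}$, Sobolev's inequality supplies the remaining term in \eqref{gradient}.

For general $G$, write $\mathfrak g=\mathfrak s\oplus\mathfrak z$, with $\mathfrak s$ semisimple and $\mathfrak z$ the center. Both $A$ and $F_A$ split accordingly. The simply connected group with Lie algebra $\mathfrak s$ is compact and maps to $G$. The case just treated thus provides a gauge $g_1$ for $A_{\mathfrak s}$. This settles the semisimple case.

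Let $\phi=I_2\operatorname{div}A_{\mathfrak z}$. The form $B=A_{\mathfrak z}+d\phi$ is divergence free and $dB=dA_{\mathfrak z}$, so its components are sums of Riesz transforms of $I_1dA_{\mathfrak z}$. It satisfies the bound in \eqref{endpoint} by Theorem \ref{abelian}, and the bound in \eqref{gradient} by the Calder\'on--Zygmund and Sobolev inequalities. The gauge $g=g_1\exp\phi$ gives $A^g=A_{\mathfrak s}^{g_1}+B$, which completes the proof.
\end{proof}

For simply connected $G$, the same lemmas give information about the Yang--Mills energy. Lemmas \ref{second} and \ref{projection} with $p=2$ produce a random gauge such that, in every dimension $d\geq3$,
\begin{align}\label{weak}
\E\,\big|\{|A^g|^2+|DA^g|>t\}\big|\leq Ct^{-2}\|F_A\|_{L^2}^2\qquad\text{for all }t>0.
\end{align}
Lemmas \ref{frame} and \ref{projection}, together with \eqref{mbounds}, give a gauge with $\|A^g\|_{L^{dp/(d-p)}}\leq C\|F_A\|_{L^p}$ whenever $1<p<d$ and $dp/(d-p)<4$. This includes $p=2$ for all $d\geq5$.

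\begin{proof}[Proof of Corollary \ref{local}]
Choose $\zeta\in C_c^\infty(B_3;[0,1])$ equal to one on $B_2$. For $a\in B_1$ let $\Psi_a(x)=a+\zeta(x)x$. Then $\Psi_a^*A$ is smooth and compactly supported. For $p\geq1$, Fubini's theorem gives
\[
\int_{B_1}\|F_{\Psi_a^*A}\|_{L^p(\R^d)}^p\,da\leq C\int_{B_3}\int_{B_1}|F_A(a+\zeta(x)x)|^p\,da\,dx\leq C\|F_A\|^p_{L^p(B_4)}.
\]
Choose $a$ for which the integrand on the left is at most its average. On $B_2$, the map $\Psi_a$ is a translation whose image contains $B_1$. So (i) follows from Theorem \ref{main}.

For (ii), take finitely many charts modelled on $B_4$ such that the images of $B_1$ cover $M$. The bundle is trivial over each chart. The preceding construction and Lemma \ref{second} give frames $V_\beta$, over the images of $B_1$, of the associated vector bundle with fiber $\R^n$. Choose smooth functions $\chi_\beta$ supported in these sets with $\sum_\beta\chi_\beta^2=1$. Placing the matrices $\chi_\beta V_\beta$ side by side yields a global frame $V$ with
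\[
\|\nabla^2V\|_{L^p(M)}+\|\nabla V\|_{L^{2p}(M)}^2\leq C\big(1+\|F_A\|_{L^p(M)}\big).
\]
The construction in Lemma \ref{projection} is pointwise and $G$-equivariant, so it defines a section of the principal bundle. We conclude as in the proof of Theorem \ref{main}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
By Corollary \ref{local}(ii), in suitable gauges the forms $A_i$ are bounded in $W^{1,r}\cap L^{2r}$. Since $2r>2$, Rellich's theorem gives a subsequence that converges weakly in $W^{1,r}$ and strongly in $L^2$. Hence $dA_i+A_i\wedge A_i$ converges to $F_A$ in the sense of distributions. The pointwise norm of the curvature is gauge invariant, so this sequence is bounded in $L^p$ and converges weakly there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Write $x=(x',x'')\in\R^4\times\R^{d-4}$, and let $\gamma=x'/|x'|\in S^3=SU(2)$. Put $A_\epsilon=\chi(|x'|/\epsilon)\gamma^{-1}d\gamma$, where $\chi$ is smooth, vanishes near zero, and equals one on $[1,\infty)$. The curvature is supported in $\{|x'|\leq\epsilon\}$ and bounded by $C\epsilon^{-2}$. It is therefore bounded in $L^2(B_4)$.

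Let $g$ be any gauge. We claim that, for almost every $|x''|<1/2$,
\begin{align}\label{slice}
\int_{|x'|<1/2}|A_\epsilon^g|^4\,dx'\geq c\log\frac1{2\epsilon}.
\end{align}
We may assume that the integral is finite, so that $g(\cdot,x'')\in W^{1,4}$. Smooth $S^3$-valued maps are dense in this class on a four-dimensional ball \cite{SU}. Hence $g(\cdot,x'')$ is continuous and of degree zero on almost every sphere $\{|x'|=r\}$. For $r>\epsilon$ we have $A_\epsilon^g=(\gamma g)^{-1}d(\gamma g)$, and $\gamma g$ has degree one on that sphere. It follows that $\int_{|x'|=r}|A_\epsilon^g|^3\geq c$, and by H\"older's inequality $\int_{|x'|=r}|A_\epsilon^g|^4\geq c/r$. Integration in $r$ proves \eqref{slice}.

This gives the assertion about $L^4$. The assertion about $W^{1,2}$ follows from \eqref{slice} and the embedding $W^{1,2}\subset L^4$ on each four-dimensional slice.
\end{proof}

\end{document}
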